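\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\bT}{\mathbf T}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bk}{\mathbf k}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\newcommand{\fd}{\mathfrak d}
\newcommand{\p}{\varphi}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
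\DeclareMathOperator{\M}{M}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lcm}{lcm}
\DeclareMathOperator{\ex}{ex}

\title[Invariant random subgroups of $\GL(R)$]{Invariant random subgroups of the finitary linear groups over a countable ring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the ergodic invariant random subgroups of the finitary general linear group $\GL(R)$, of its elementary subgroup $E(R)$ and of all groups in between, for every countable ring $R$. The case of a finite field is a theorem of Atar and Levit. In general the subgroup is the kernel of a random homomorphism from the stabilizer of a random row and a random column to an abelian group, and its law determines the reduced parameters up to isomorphism. The laws carried by no proper congruence subgroup correspond to triples consisting of a finite left module $A$, a finite right module $B$ and a subgroup of $K_1(R)\oplus\Tor_1^R(B,A)$. For $\SL_\infty(\ZZ)$ we describe all the ergodic laws by explicit congruences. The proof rests on de Finetti's theorem and Pontryagin duality.
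\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be a countable associative ring with identity, and let $\Gamma=\GL(R)=\bigcup_n\GL_n(R)$ be its finitary general linear group. The elementary matrices generate the commutator subgroup $E(R)$, and $K_1(R)=\Gamma/E(R)$. If $R$ is a field or $\ZZ$ then $E(R)=\SL_\infty(R)$. A two-sided ideal $I$ defines the congruence subgroup $\Gamma(I)=\ker(\GL(R)\to\GL(R/I))$.

An \emph{invariant random subgroup} of a countable group $G$ is a conjugation-invariant Borel probability measure on the compact space $\Sub(G)\subseteq\{0,1\}^G$ of its subgroups \cite{AGV}. Confirming a conjecture of Thomas, Atar and Levit \cite{AL} proved that every ergodic invariant random subgroup of $\SL_\infty(\FF_q)$ other than $\delta_{\{1\}}$ is the stabilizer of $k$ Haar random vectors and $\ell$ Haar random functionals. For $\GL_\infty(\FF_q)$ one may also confine the determinant to a subgroup of $\FF_q^\times$. Our goal is to replace the finite field by an arbitrary countable ring.

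The parameters of the classification form an algebraic object $\fd$ which we call a \emph{datum} (Definition~\ref{def:datum}). It consists of an ideal $I$, a profinite left module $A$, a profinite right module $B$, a countable abelian group $D$ and some additive maps relating them. To construct a random subgroup, choose independently a Haar random row $\p\in B^\NN$ and a Haar random column $v\in A^\NN$. The datum specifies products $\p*X$ and $X*v$ for matrices $X$ over $I$, and hence a stabilizer
\[
S(\p,v)=\{g\in\Gamma(I):\ \p*(g-1)=0,\ (g-1)*v=0\}.
\]
It also specifies a homomorphism $\kappa:\Gamma(I)\to D$ and a compact coset $\beta(\p,v)$ of additive maps into $D$. Choose $\lambda\in\beta(\p,v)$ uniformly and let $\mu_\fd$ be the law of
\begin{equation}\label{eq:H}
H=\{g\in S(\p,v):\ \kappa(g)+\lambda(g-1)=0\}.
\end{equation}
A datum is \emph{reduced} if $A$, $B$ and $D$ have no redundant part (Definition~\ref{def:reduced}).

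\begin{theorem}\label{thm:main}
Let $R$ be any countable ring. The map $\fd\mapsto\mu_\fd$ is a bijection from the isomorphism classes of reduced data onto the ergodic invariant random subgroups of $\GL(R)$.

If $E(R)\le G\le\GL(R)$, then the ergodic invariant random subgroups of $G$ are those $\mu_\fd$ for which some homomorphism $\rho:D\to\Gamma/G$ kills the values of all members of the cosets $\beta(\p,v)$ and satisfies $\rho(\kappa(g))=gG$ for all $g\in\Gamma(I)$.
\end{theorem}

\begin{example}
Two phenomena which are absent over a field occur already for $R=\ZZ$. Let $p$ be a prime.
\begin{enumerate}
\item Choose a row $\p$ and a column $v$ uniformly in $(\ZZ/p^2)^\NN$. On their stabilizer modulo $p$, the map $g\mapsto \p(g-1)v/p\in\ZZ/p$ is a homomorphism. Its kernel is an ergodic invariant random subgroup, of index $p$ in the stabilizer.
\item Choose independent uniform elements $c_{ij}\in\ZZ/p$. The matrices $1+pX\in\SL_\infty(\ZZ)$ with $\sum c_{ij}X_{ij}=0$ form an ergodic invariant random subgroup, in whose definition no vector or functional appears.
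\end{enumerate}
The coset $\beta(\p,v)$ combines these two constructions.
\end{example}

The \emph{level} of an invariant random subgroup is the smallest ideal $I$ such that $H\le\Gamma(I)$ almost surely. The level of $\mu_\fd$ is the ideal in $\fd$. At level $R$ the parameters are familiar objects. Let $A$ be a finite left module and $B$ a finite right module. Write $A=F/Q_0$ with $F$ free. If $\p X=0$ and $Xv=0$, lift $v$ to a column $\tilde v$ over $F$ and put
\begin{equation}\label{eq:tor}
\langle\p,X,v\rangle=\sum_i\p_i\otimes(X\tilde v)_i\in\ker(B\otimes_RQ_0\to B\otimes_RF)=\Tor_1^R(B,A).
\end{equation}
This is the standard symbol for an element of $\Tor_1$, and it is independent of the choices \cite[\S V.7]{ML}. For a subgroup $T\le K_1(R)\oplus\Tor_1^R(B,A)$ let $\mu_{A,B}^T$ be the law of
\[
\{g\in\Gamma:\ \p g=\p,\ gv=v,\ (gE(R),\langle\p,g-1,v\rangle)\in T\},
\]
where $(\p,v)\in B^\NN\times A^\NN$ is Haar random.

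\begin{theorem}\label{thm:full}
The ergodic invariant random subgroups of $\GL(R)$ of level $R$ are the measures $\mu_{A,B}^T$. Those of $E(R)$ are the ones with $T\le\Tor_1^R(B,A)$. We have $\mu_{A,B}^T=\mu_{A',B'}^{T'}$ if and only if some pair of isomorphisms $A\cong A'$, $B\cong B'$ carries $T$ to $T'$.
\end{theorem}

For $R=\FF_q$ the only other level is $0$, we have $A=\FF_q^k$, $B=\FF_q^\ell$ and $K_1(R)=\FF_q^\times$, and $\Tor_1$ vanishes. This recovers \cite[Theorems 1.1 and 1.2]{AL}.

Over a Noetherian ring the modules in a reduced datum are finite at every level (Proposition~\ref{prop:noeth}). For the integers this leads to the following list. Fix positive integers $d,m_1,\dots,m_\ell,n_1,\dots,n_k$ with $k,\ell\ge0$. Fix a finite abelian group $D$, a subgroup $C\le D$ with $dC=0$, and elements $\epsilon_{ij}\in D$ with $d\gcd(m_i,n_j)\epsilon_{ij}=0$. Choose independently Haar random rows $\p^1,\dots,\p^\ell$ and columns $v^1,\dots,v^k$ over the profinite integers $\widehat\ZZ$, and uniform elements $c_{ab}\in C$ for $a,b\in\NN$. Consider the set of all $1+dX\in\SL_\infty(\ZZ)$, with $X$ integral, such that
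\begin{equation}\label{eq:Z}
\begin{gathered}
\p^iX\equiv0\pmod{m_i}\ \text{ for all }i,\qquad Xv^j\equiv0\pmod{n_j}\ \text{ for all }j,\\
\sum_{i,j}\frac{\p^iXv^j}{\lcm(m_i,n_j)}\,\epsilon_{ij}+\sum_{a,b}X_{ab}c_{ab}=0.
\end{gathered}
\end{equation}

\begin{theorem}\label{thm:Z}
The ergodic invariant random subgroups of $\SL_\infty(\ZZ)$ are $\delta_{\{1\}}$ and the laws of the subgroups \eqref{eq:Z}. In particular there are countably many of them.
\end{theorem}

\subsection{Earlier work}
The Dirac measures among invariant random subgroups are the normal subgroups, which were described for $\GL(R)$ by Bass \cite{Bass}. In finite rank $n\ge3$, an ergodic invariant random subgroup of $\SL_n(\ZZ)$ is central or of finite index by the Stuck--Zimmer theorem \cite{SZ}.

The proof in \cite{AL} uses Skudlarek's characters \cite{Sku}, Vershik's invariant random subgroups of the finitary symmetric group \cite{Ver}, and the overgroups of Singer cycles. We use none of these. We do borrow the idea of \emph{red} coordinates from \cite[\S6.3]{AL}.

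Invariant random subspaces of $\bigoplus_\NN\FF_q$ were classified by Gnedin and Olshanski \cite{GO}. Bowen, Grigorchuk and Kravchenko \cite{BGK} treated $\bigoplus_\NN\ZZ$ and $\bigoplus_\NN\ZZ/n$ by means of de Finetti's theorem, duality and random homomorphisms. Section~\ref{sec:measures} adapts their method to modules, and in doing so extends \cite[Theorem 1.3]{AL}. The commutator argument of Section~\ref{sec:sandwich} is in the spirit of \cite{Bass} and of Zheng's double commutator lemma \cite{Zh}. It uses a matrix identity of Vaserstein \cite{Vas} and the elementary commutators studied by Vavilov and Zhang \cite{VZ}. The description of a random matrix as a bilinear term plus independent noise in Section~\ref{sec:hom} has precedents in the theory of exchangeable arrays \cite{Ald} and in the work of Bufetov and Qiu over local fields \cite{BQ}.

\subsection{Proof outline}
Let $H$ be a random subgroup whose law is invariant and ergodic. We recover its datum in three stages.
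\begin{enumerate}
\item The transvections in $H$ define a module $P$ of columns and a module $Q$ of rows. These are the annihilators of a Haar random row and a Haar random column. The associated stabilizer $S$ contains $H$, and $H$ contains $[S,S]$.
\item We encode $H$ by a random homomorphism $\chi$ from a fixed countable abelian group to a torus. Part of $\chi$ is constant, part is bilinear in a second random row and column, and the rest is uniformly distributed.
\item A Baire category argument shows that on $S$ the values of $\chi$ lie in a fixed countable group $D$. This produces a datum.
\end{enumerate}
Uniqueness is proved by joining two constructions of the same random subgroup.

\subsection{Organization}
Section~\ref{sec:group} contains the algebraic preliminaries and the definition of a datum. Section~\ref{sec:measures} classifies invariant measures on compact modules. In Section~\ref{sec:datum} we construct the measures $\mu_\fd$ and distinguish them. Sections~\ref{sec:sandwich} and~\ref{sec:hom} carry out stages (1) and (2). Section~\ref{sec:end} carries out stage (3) and proves the three theorems.

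\subsection{Standing assumptions and notations}
Compact groups are metrizable, and each ring element acts continuously on a compact module. Countable groups are discrete, and groups of homomorphisms carry the pointwise topology. The \emph{uniform} measure on a coset of a compact group is the translate of its Haar probability measure. We write $\TT=\mathbb R/\ZZ$, $\bT=\TT^\NN$, $\ex(t)=e^{2\pi it}$ and $[n]=\{1,\dots,n\}$. The Pontryagin dual of $L$ is $L^\vee$.

For $m,n\le\infty$ we let $\M_{m,n}(L)$ be the group of $m\times n$ matrices over $L$ with finitely many non-zero entries, and $\M_\infty(L)=\M_{\infty,\infty}(L)$. The standard columns and rows are $e_i$ and $e_i^*$. Every statement about rows has a mirror image about columns, with the same proof.

A \emph{system} is a measure-preserving action on a standard probability space. A random object defined on a system is \emph{equivariant} if it is given by an equivariant measurable map.

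\section{The finitary general linear group}\label{sec:group}

In this section we fix notation for matrices and define the parameters of the classification.

\subsection{Elementary matrices}
Let $\Gamma_n=\GL_n(R)$, and let $\Gamma_{>n}\cong\Gamma$ be the subgroup supported on the indices greater than $n$. For a column $u$ and a row $w$ over $R$, and an index $j$ outside their supports, put
\[
x_j(u)=1+ue_j^*,\qquad y_j(w)=1+e_jw,\qquad E_{ij}(r)=x_j(e_ir).
\]
If $g\in\Gamma_n$, if $u$ and $w$ are supported in $[n]$, and if $j>n$, then
\begin{equation}\label{eq:conj}
\begin{aligned}
gx_j(u)g^{-1}&=x_j(gu),& x_j(u)\,g\,x_j(u)^{-1}&=x_j(-(g-1)u)\,g,\\
gy_j(w)g^{-1}&=y_j(wg^{-1}),\quad& y_j(w)\,g\,y_j(w)^{-1}&=g\,y_j(w(g-1)).
\end{aligned}
\end{equation}
Let $E(R,I)$ be the normal subgroup of $\Gamma$ generated by the $E_{ij}(r)$ with $r\in I$. Whitehead's lemma states that $\diag(g,g^{-1})\in E(R,I)$ for all $g\in\Gamma_n\cap\Gamma(I)$; see \cite{Bass} or \cite[Chapter III]{Wei}. In particular $\Gamma=E(R)\Gamma_{>n}$ for every $n$. The relation $[E_{ik}(r),E_{kj}(s)]=E_{ij}(rs)$ gives the first inclusion in
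\begin{equation}\label{eq:delta}
E(R,I^2)\le[\Gamma(I),\Gamma(I)]\le\Gamma(I^2).
\end{equation}
The second holds because $g\mapsto g-1$ is a homomorphism from $\Gamma(I)$ to $\M_\infty(I/I^2)$.

\begin{lemma}\label{lem:intermediate}
Let $E(R)\le G\le\Gamma$. The ergodic invariant random subgroups of $G$ are those of $\Gamma$ which are carried by $\Sub(G)$.
\end{lemma}

\begin{proof}
An event depending only on $H\cap\Gamma_n$ is $\Gamma_{>n}$-invariant. Since $\Gamma=E(R)\Gamma_{>n}$, every $E(R)$-invariant measure on $\Sub(\Gamma)$ is $\Gamma$-invariant. So the invariant random subgroups of $G$ form a face of the convex set of those of $\Gamma$, and the ergodic measures are the extreme points.
\end{proof}

To a subgroup $H\le\Gamma$ we attach the sets
\begin{align*}
P(H)&=\{u\in\M_{\infty,1}(R):\ x_j(u)\in H\text{ for infinitely many }j\},\\
Q(H)&=\{w\in\M_{1,\infty}(R):\ y_j(w)\in H\text{ for infinitely many }j\}.
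\end{align*}
They depend on $H$ in a Borel way, and equivariantly by \eqref{eq:conj}.

\subsection{Data}
Let $L$ be a countable $R$-bimodule. A \emph{left $L$-pairing} consists of a profinite left module $A$, a countable left module $N$ and a biadditive map $L\times A\to N$, $(l,a)\mapsto l*a$. We require that this map is locally constant in $a$, that its values generate $N$ additively, and that
\[
(slt)*a=s\,(l*ta)\qquad(s,t\in R).
\]
Right pairings $B\times L\to N'$ are defined symmetrically. We extend $*$ to matrices by the rule of matrix multiplication.

Suppose that an ideal $I$, a left $I$-pairing and a right $I$-pairing are given. For a row $\p\in B^m$ and a column $v\in A^n$, where $m,n\le\infty$, put
\begin{gather*}
P(\p)=\{u\in\M_{m,1}(I):\p*u=0\},\qquad Q(v)=\{w\in\M_{1,n}(I):w*v=0\},\\
J(\p,v)=\{X\in\M_{m,n}(I):\p*X=0,\ X*v=0\}.
\end{gather*}
For a subgroup $C\le\Hom(I,D)$ let $C_{m,n}$ be the group of maps $\M_{m,n}(I)\to D$ of the form $X\mapsto\sum c_{ij}(X_{ij})$ with $c_{ij}\in C$. We abbreviate $C_\infty=C_{\infty,\infty}$.

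\begin{definition}\label{def:datum}
A \emph{datum} consists of
\begin{itemize}
\item a two-sided ideal $I$, a left pairing $I\times A\to N$ and a right pairing $B\times I\to N'$;
\item a countable abelian group $D$ and a compact subgroup $C\le\Hom(I,D)$ which is closed under $c\mapsto c(s\,\cdot\,t)$ for all $s,t\in R$;
\item for all finite $m,n$ and all $(\p,v)\in B^m\times A^n$, a coset $\beta(\p,v)\subseteq\Hom(J(\p,v),D)$ of the group of restrictions of $C_{m,n}$;
\item a homomorphism $\kappa:\Gamma(I)\to D$.
\end{itemize}
These are subject to the following conditions.
\begin{enumerate}
\item[(D1)] If $\lambda\in\beta(\p,v)$, $s\in\M_{m,m'}(R)$ and $t\in\M_{n',n}(R)$, then $X\mapsto\lambda(sXt)$ belongs to $\beta(\p s,tv)$.
\item[(D2)] For each finite $F\subseteq\M_{m,n}(I)$, the finite set $\beta(\p,v)|_F$ is a locally constant function on the open subgroup $\{(\p,v):F\subseteq J(\p,v)\}$.
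\item[(D3)] If $\lambda\in\beta(\p,v)$, $u\in P(\p)$ and $w\in Q(v)$, then $\lambda(uw)=0$.
\item[(D4)] For each $\tau\in\Gamma$ there is $c\in C_\infty$ with $\kappa(\tau g\tau^{-1})=\kappa(g)+c(g-1)$ for all $g\in\Gamma(I)$.
\end{enumerate}
Two data are \emph{isomorphic} if they have the same ideal and there are isomorphisms between their respective $A,B,N,N',D$ which match the pairings, $C$ and $\beta$, and which match $\kappa$ up to the addition of a map $g\mapsto c(g-1)$ with $c\in C_\infty$.
\end{definition}

The model for $\beta$ is the symbol \eqref{eq:tor}, with $C=0$. If $A$ and $B$ are finite, and the entries of $\ba$ and $\bb$ generate them, then by (D1) a single homomorphism in $\beta(\bb,\ba)$ determines $\beta$.

We record two consequences of the axioms:
\begin{equation}\label{eq:zero}
0\in\beta(0,v),\quad 0\in\beta(\p,0),\qquad\text{and}\qquad \kappa\circ E_{ij}\in C.
\end{equation}
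For the first, take $s=0$ or $t=0$ in (D1). For the second, take $\tau=E_{ik}(1)$ and $g=E_{kj}(r)$ in (D4).

\begin{definition}\label{def:reduced}
An element $a\in A$ is \emph{null} if $I*a=0$ and $0\in\beta(\p,a)$ for all finite rows $\p$. Null elements of $B$ are defined symmetrically. A datum is \emph{reduced} if $A$ and $B$ have no non-zero null elements, and $D$ is generated by the values of $\kappa$ and of the members of the cosets $\beta(\p,v)$.
\end{definition}

\begin{lemma}\label{lem:reduce}
The null elements form closed submodules of $A$ and $B$. The pairings and $\beta$ descend to the quotients by these submodules. After shrinking $D$, the resulting datum is reduced.
\end{lemma}

\begin{proof}
Let $a$ be null, $v\in A^n$ and $t\in\M_{n,1}(R)$. Choose $\lambda\in\beta\bigl(\p,\binom va\bigr)$. By (D1), the maps
\[
X\mapsto\lambda(X\ \ Xt),\qquad X\mapsto\lambda(X\ \ 0),\qquad u\mapsto\lambda(0\ \ u)
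\]
belong to $\beta(\p,v+ta)$, $\beta(\p,v)$ and $\beta(\p,a)$ respectively. The third is the restriction of some $c\in C_{m,1}$, so the first two differ by $X\mapsto c(Xt)$. Hence $\beta(\p,v+ta)=\beta(\p,v)$ for all $\p,v,t$. Conversely, an element with $I*a=0$ and this invariance property is null by \eqref{eq:zero}. So the null elements form a submodule modulo which $\beta$ is well defined. It is closed by (D2), since a compact set of homomorphisms is determined by its restrictions to finite sets. The axioms pass to the quotients, and null elements of the quotients lift to null elements.
\end{proof}

\section{Invariant measures on compact modules}\label{sec:measures}

This section contains the probabilistic tools. If $A$ is a compact left module and $B$ a compact right module, then $\Gamma$ acts on $B^\NN\times A^\NN$ by $\tau(\p,v)=(\p\tau^{-1},\tau v)$.

\begin{proposition}\label{prop:finetti}
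Every ergodic invariant probability measure on $B^\NN\times A^\NN$ is the Haar measure of $B_0^\NN\times A_0^\NN$ for some closed submodules $B_0\le B$ and $A_0\le A$. Every invariant probability measure is a mixture of such measures.
\end{proposition}

\begin{proof}
By ergodic decomposition it suffices to prove the first statement. By de Finetti's theorem the pairs $(\p_i,v_i)$ are conditionally i.i.d.\ given the limit $\nu$ of their empirical measures. An element of $\Gamma$ changes finitely many coordinates, so $\nu$ is invariant and hence constant. Let $B_0$ and $A_0$ be the closed submodules generated by the supports of its marginals.

Invariance under $E_{21}(r)$ shows that $(\p_2,v_2+rv_1)$ has law $\nu$. Hence
\[
\hat\nu(\psi,\alpha)=\hat\nu(\psi,\alpha)\,\EE\ex(\alpha(rv_1))\qquad(\psi\in B^\vee,\ \alpha\in A^\vee).
\]
If $\hat\nu(\psi,\alpha)\ne0$, then $\alpha(rv_1)=0$ almost surely for every $r$, so $\alpha$ kills $A_0$. In the same way $\psi$ kills $B_0$. Thus $\hat\nu$ is the indicator function of $(B_0\times A_0)^\perp$.
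\end{proof}

\begin{lemma}\label{lem:kernel}
Let $\Gamma$ act by automorphisms on a countable abelian group $\cA$, and let $\cL\le\cA$ be an equivariant random subgroup on some system. On an extension of the system there is an equivariant random homomorphism $\cA\to\bT$ with kernel $\cL$. If the system is ergodic, the extension can be taken ergodic.
\end{lemma}

\begin{proof}
Given the point of the system, choose a Haar random element of $\Hom(\cA/\cL,\bT)$. Its law depends continuously and equivariantly on $\cL$. Each of its independent coordinates kills a given element outside $\cL$ with probability at most $1/2$, so its kernel is almost surely $\cL$. If the original system is ergodic, then almost every ergodic component of the extension is again an extension with this property.
\end{proof}

\begin{proposition}\label{prop:submodule}
Let $L$ be a countable bimodule and $Q\le\M_{1,\infty}(L)$ an equivariant random left submodule on an ergodic system. There are a sub-bimodule $L_0\le L$, a left pairing $L_0\times A\to N$ and, on an ergodic extension, an equivariant Haar distributed $v\in A^\NN$ such that almost surely
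\[
Q=\{w\in\M_{1,\infty}(L_0):w*v=0\}.
\]
In particular, almost surely every $l\in L_0$ satisfies $le_i^*\in Q$ for some $i$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:kernel}, $Q$ is the kernel of an equivariant map $w\mapsto\sum v_i(w_i)$ with $v_i\in\Hom(L,\bT)$. The latter group is a compact left module under $(ra)(l)=a(lr)$. By Proposition~\ref{prop:finetti}, the $v_i$ are independent and Haar distributed in a closed submodule $A_0$.

Let $L_0$ be the set of $l\in L$ for which the compact group $A_0(l)\le\bT$ is finite. It is a right submodule. The sum $\sum v_i(w_i)$ is Haar distributed in $\sum A_0(w_i)$, so it vanishes with positive probability if and only if all the $w_i$ lie in $L_0$. Hence $Q\le\M_{1,\infty}(L_0)$ almost surely, and $L_0$ is a left submodule because $Q$ is.

Let $A$ be the profinite module of restrictions of $A_0$ to $L_0$. Put $l*a=a(l)$ and $N=\sum_{l\in L_0}A_0(l)$. Almost surely the sequence $(v_i)$ is dense in $A$. Fix one such sample. It identifies $N$ with the left module $\M_{1,\infty}(L_0)/Q$. For this module structure on $N$ every $v_i$ is left linear, and by density so is every $a\in A$.
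\end{proof}

\section{The invariant random subgroup of a datum}\label{sec:datum}

We now show that the measures $\mu_\fd$ are ergodic invariant random subgroups, and that non-isomorphic reduced data give distinct measures.

\subsection{Construction}
Fix a datum $\fd$ and let $(\p,v)\in B^\NN\times A^\NN$. The set $S(\p,v)=\Gamma\cap(1+J(\p,v))$ is a group, since
\begin{equation}\label{eq:product}
gh-1=(g-1)+(h-1)+(g-1)(h-1),\qquad g^{-1}-1=-g^{-1}(g-1)=-(g-1)g^{-1}.
\end{equation}
Let $\beta(\p,v)\subseteq\Hom(J(\p,v),D)$ be the inverse limit of the cosets $\beta(\p_{[n]},v_{[n]})$ under restriction. By compactness it is a coset of the group of restrictions of $C_\infty$. For $\lambda\in\beta(\p,v)$ the map
\[
\theta:S(\p,v)\to D,\qquad\theta(g)=\kappa(g)+\lambda(g-1)
\]
is a homomorphism, by \eqref{eq:product} and (D3). Choose $(\p,v)$ by Haar measure and then $\lambda$ uniformly; the conditional law is measurable in $(\p,v)$ by (D2). Let $\Omega_\fd$ be the resulting probability space of triples $(\p,v,\theta)$. The measure $\mu_\fd$ is the law of $H=\ker\theta$, as in \eqref{eq:H}. It is unchanged by isomorphisms of data and by the reduction in Lemma~\ref{lem:reduce}.

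The following consequence of \eqref{eq:zero} will be used several times.
\begin{enumerate}
\item[$(\dagger)$] Let $Z,Z'\subseteq\NN$ be finite and disjoint, and let $X$ range over the matrices in $J(\p,v)$ supported on $Z\times Z'$. Given $(\p,v)$, the map $X\mapsto\theta(1+X)$ is uniform in $\beta(\p_Z,v_{Z'})$. For pairwise disjoint blocks $Z\times Z'$ these maps are conditionally independent.
\end{enumerate}

\begin{proposition}\label{prop:model}
The formula $\tau(\p,v,\theta)=(\p\tau^{-1},\tau v,\theta(\tau^{-1}\cdot\tau))$ makes $\Omega_\fd$ an ergodic system. Hence $\mu_\fd$ is an ergodic invariant random subgroup. Almost surely $P(H)=P(\p)$ and $Q(H)=Q(v)$, and the level of $\mu_\fd$ is $I$. If $\fd$ is reduced, then $\theta$ is almost surely surjective.
\end{proposition}

\begin{proof}
By (D1) and (D4), $\tau$ maps the coset of possible $\theta$ over $(\p,v)$ affinely onto the coset over $(\p\tau^{-1},\tau v)$. So the measure is invariant. The restrictions of $(\p,v,\theta)$ to two disjoint finite sets of indices are independent. An invariant event is approximated by an event depending on finitely many indices, and equally well by an independent translate of the latter under a permutation. Its probability is therefore $0$ or $1$.

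Since $H\le S(\p,v)$, we have $Q(H)\subseteq Q(v)$. Conversely, let $w\in\M_{1,n}(I)$ and condition on a column $v$ with $w*v=0$. By $(\dagger)$ the events $\{y_j(w)\in H\}$ with $j>n$ are independent and equally likely. Their probability is positive, because by (D2) and \eqref{eq:zero} the finite set $\beta(b,v_{[n]})(w)$ is defined and contains $0$ for all $b$ near $0$. So $w\in Q(H)$ almost surely. It follows that $I$ is the set of entries of rows in $Q(H)$, and hence is the level.

Let $X\in J(\p^0,v^0)$ and $\lambda^0\in\beta(\p^0,v^0)$ for some finite $\p^0,v^0$. Place $X$ in a block $Z\times Z'$ as in $(\dagger)$. With positive probability $(\p_Z,v_{Z'})$ is near $(\p^0,v^0)$ and $\theta(1+X)=\lambda^0(X)$. Similarly, if $g\in\Gamma_n\cap\Gamma(I)$, then with positive probability $(\p_{[n]},v_{[n]})$ is near $0$ and $\theta(g)=\kappa(g)$. The image of $\theta$ is invariant, so by ergodicity it almost surely contains all these values.
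\end{proof}

\subsection{Distinctness}

\begin{proposition}\label{prop:unique}
If $\fd_1$ and $\fd_2$ are reduced and $\mu_{\fd_1}=\mu_{\fd_2}$, then $\fd_1\cong\fd_2$.
\end{proposition}

\begin{proof}
The two ideals equal the common level $I$. Take a typical ergodic component of the relatively independent joining of $\Omega_{\fd_1}$ and $\Omega_{\fd_2}$ over $H$. This is an ergodic system carrying triples $(\p^1,v^1,\theta^1)$ and $(\p^2,v^2,\theta^2)$ with the original marginals and with $\ker\theta^1=\ker\theta^2$.

By Proposition~\ref{prop:model} we have $P(\p^1)=P(\p^2)$ and $Q(v^1)=Q(v^2)$. So $\theta^1$ and $\theta^2$ are surjections with the same domain and the same kernel. The isomorphism $D_1\to D_2$ given by $\theta^1(g)\mapsto\theta^2(g)$ is an invariant random variable, hence constant. The same holds for the isomorphism $N_1\to N_2$ given by $w*v^1\mapsto w*v^2$, and for its mirror image. We use these isomorphisms as identifications, so that $\theta^1=\theta^2=\theta$.

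By Proposition~\ref{prop:finetti}, the pair $((\p^1,\p^2),(v^1,v^2))$ is Haar distributed in $B^\NN\times A^\NN$, where $B\le B_1\times B_2$ and $A\le A_1\times A_2$ are closed submodules projecting onto both factors. By density, $r*a_1=r*a_2$ for all $(a_1,a_2)\in A$ and $r\in I$, and likewise for $B$.

We show next that $C_1=C_2$. Fix a finite set $F\subseteq I$. For $h=1,2$ choose a product $O_h\le B_h\times A_h$ of open subgroups on which $F\subseteq J(b,a)$ and $\beta_h(b,a)|_F=C_h|_F$. Put $Z_h=\{i:(\p^h_i,v^h_i)\in O_h\}$. Given $(\p^1,v^1)$, the restrictions $(\theta\circ E_{ij})|_F$ for distinct $i,j\in Z_1$ are independent and uniform in the finite group $C_1|_F$, by $(\dagger)$. Let $f$ be the order of this group and let $\varepsilon>0$. The probability that a given value is omitted on some subset of $Z_1\cap[n]$ of size at least $\varepsilon n$ is at most
\[
2^n(1-1/f)^{\varepsilon n(\varepsilon n-1)}
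\]
for large $n$. This is summable. So almost surely every value occurs on every subset of $Z_1$ of positive density. The set $Z_1\cap Z_2$ has positive density, and the values on it lie in $C_2|_F$. Hence $C_1|_F\subseteq C_2|_F$. By symmetry and compactness, $C_1=C_2=C$.

By $(\dagger)$, the cosets $\beta_1(\p^1_Z,v^1_{Z'})$ and $\beta_2(\p^2_Z,v^2_{Z'})$ almost surely meet, and so they are equal. By (D2), $\beta_1$ and $\beta_2$ then agree at every point of $B^m\times A^n$. If $(a,0)\in A$, it follows from \eqref{eq:zero} that $a$ is null, so $a=0$. By symmetry $A$ and $B$ are graphs of isomorphisms, which match the pairings and $\beta$.

Lastly, let $F\subseteq\Gamma_n\cap\Gamma(I)$ be finite. With positive probability the first $n$ coordinates of all four sequences are near $0$. Then $F$ lies in the domain of $\theta$, and on $F$ the map $\theta$ differs from each of $\kappa_1,\kappa_2$ by a map $g\mapsto c(g-1)$ with $c\in C_\infty$. Since $C_\infty$ is compact, $\kappa_1-\kappa_2$ has this form on all of $\Gamma(I)$.
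\end{proof}

\section{The row and column modules of an invariant random subgroup}\label{sec:sandwich}

In this section and the next we fix an ergodic invariant random subgroup $\mu$ of $\Gamma$. Let $H$ have law $\mu$, and write $P=P(H)$ and $Q=Q(H)$.

\subsection{The stabilizer containing $H$}

\begin{lemma}\label{lem:PQ}
The following hold almost surely.
\begin{enumerate}
\item $P$ is a right submodule and $Q$ is a left submodule.
\item Given finitely many $u\in P$ and $w\in Q$, there are infinitely many $j$ for which all the $x_j(u)$ and $y_j(w)$ lie in $H$.
\item If $w$ is supported in $[n]$ and $y_k(w)y_j(w)^{-1}\in H$ for some distinct $j,k>n$, then $w\in Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$, and consider only $u$ and $w$ supported in $[n]$. The $x_j(u)$ with $j>n$ generate an abelian group normalized by $\Gamma_{>n}$, and so do the $y_j(w)$. Apply Lemma~\ref{lem:kernel}, for the group $\Gamma_{>n}$, to the intersections of $H$ with these two groups. We obtain random elements $a_j\in\Hom(\M_{n,1}(R),\bT)$ and $b_j\in\Hom(\M_{1,n}(R),\bT)$ with
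\[
x_j(u)\in H\iff a_j(u)=0,\qquad y_j(w)\in H\iff b_j(w)=0,
\]
and $y_k(w)y_j(w)^{-1}\in H$ if and only if $b_k(w)=b_j(w)$. With the module structures $(ra)(u)=a(ur)$ and $(br)(w)=b(rw)$, the law of $(b_j,a_j)_{j>n}$ is $\Gamma_{>n}$-invariant. By Proposition~\ref{prop:finetti} we may condition so that these pairs are independent and Haar distributed in a product $B_0\times A_0$ of closed submodules.

Now almost surely $u\in P$ if and only if $A_0(u)$ is finite, and $w\in Q$ if and only if $B_0(w)$ is finite. This gives (1). The conditions in (2) define an open subgroup of $B_0\times A_0$, which is visited infinitely often. If $B_0(w)$ is infinite, then the $b_j(w)$ are almost surely distinct, which gives (3).
\end{proof}

Let $S$ be the set of $g\in\Gamma$ such that the columns of $g-1$ lie in $P$ and its rows lie in $Q$. It is a group by \eqref{eq:product}.

\begin{lemma}\label{lem:upper}
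Almost surely $H\le S$.
\end{lemma}

\begin{proof}
Fix $g\in\Gamma_n$ and a row $w$ supported in $[n]$. Let $F$ be the set of subgroups $H$ satisfying Lemma~\ref{lem:PQ}(3) for which $g\in H$ and $w(g-1)\notin Q(H)$. We claim that the conjugates of $F$ by the elements $y_j(w)$, $j>n$, are pairwise disjoint. Otherwise $H=tH't^{-1}$ for some $H,H'\in F$, where $t=y_k(w)y_j(w)^{-1}$ and $j\ne k$. Then $H$ contains
\[
g^{-1}tgt^{-1}=y_k(w(g-1))\,y_j(w(g-1))^{-1},
\]
so $w(g-1)\in Q(H)$, a contradiction. Hence $\mu(F)=0$. Taking $w=e_i^*$ proves the condition on rows, and the condition on columns is its mirror image.
\end{proof}

Apply Proposition~\ref{prop:submodule} to $Q$ with $L=R$, and its mirror image to $P$. This gives two ideals $I_Q$ and $I_P$. If $r\in I_P$, then almost surely $e_ir\in P$ for some $i$, and Lemma~\ref{lem:upper} shows that
\begin{equation}\label{eq:red}
x_j(e_ir)\in H\quad\Longrightarrow\quad re_j^*\in Q.
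\end{equation}
Hence $I_P\subseteq I_Q$, and by symmetry $I_P=I_Q=I$. Thus, on an ergodic extension, there are $I$-pairings and equivariant Haar distributed sequences $\p^1\in B_1^\NN$ and $v^1\in A_1^\NN$ with
\begin{equation}\label{eq:first}
P=P(\p^1),\qquad Q=Q(v^1),\qquad S=S(\p^1,v^1)\le\Gamma(I).
\end{equation}

\subsection{Commutators contained in $H$}
Put $\Delta=[\Gamma(I),\Gamma(I)]$. Let $PQ\le\M_\infty(I^2)$ be the additive group generated by the products $uw$ with $u\in P$ and $w\in Q$.

\begin{proposition}\label{prop:lower}
Almost surely $\Delta\cap(1+PQ)\subseteq H$.
\end{proposition}

\begin{proof}
Fix a subgroup $H$ with the almost sure properties established above. Let $\cF$ be the filter on $\NN$ generated by the cofinite sets, the sets $\{j:x_j(u)\in H\}$ with $u\in P$, and the sets $\{j:y_j(w)\in H\}$ with $w\in Q$. Its members are infinite by Lemma~\ref{lem:PQ}(2). We say that a statement holds for \emph{generic} $\bk$ if it holds for all tuples $\bk$ of distinct elements of some member of $\cF$. For $h\in\Gamma_m$ and an $m$-tuple $\bk$, let $h_\bk$ be the copy of $h$ on the coordinates $\bk$. Define the subgroup
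\[
K=\{h\in\Gamma(I^2):h_\bk\in H\text{ for generic }\bk\}.
\]

\emph{Step 1.} Let $U\in\M_{n,m}(I)$ have its columns in $P$, let $W\in\M_{m,n}(I)$ have its rows in $Q$, and suppose that $g=1+UW$ is invertible. Then $1+WU$ has inverse $1-Wg^{-1}U$, and
\[
\begin{pmatrix}g&0\\0&(1+WU)^{-1}\end{pmatrix}=
\begin{pmatrix}1&0\\-Wg^{-1}&1\end{pmatrix}
\begin{pmatrix}1&U\\0&1\end{pmatrix}
\begin{pmatrix}1&0\\W&1\end{pmatrix}
\begin{pmatrix}1&-g^{-1}U\\0&1\end{pmatrix}.
\]
The rows of $Wg^{-1}=(1+WU)^{-1}W$ lie in $Q$, and the columns of $g^{-1}U=U(1+WU)^{-1}$ lie in $P$. If the second block is placed on a generic tuple, all four factors therefore lie in $H$. So
\begin{equation}\label{eq:swap}
1+UW\in H\iff1+WU\in K.
\end{equation}

\emph{Step 2.} Call an index $j$ \emph{red} for a finite set $F\subseteq I$ if $e_jF\subseteq P$ and $Fe_j^*\subseteq Q$. By \eqref{eq:red} and its mirror image, the red indices for $F$ form a member of $\cF$.

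Every $h\in\Gamma_m\cap\Gamma(I^2)$ can be written as $1+ab$ with rectangular matrices $a,b$ over $I$. If the indices in $\bk$ are red for the entries of $a$ and $b$, then \eqref{eq:swap} applies to $h_\bk$ and gives
\begin{equation}\label{eq:swap2}
h_\bk\in H\iff1+ba\in K.
\end{equation}
The right side does not involve $\bk$. Hence $1+ab\in K$ if and only if $1+ba\in K$, and this holds as soon as $h_\bk\in H$ for a single red tuple. Conjugation by $\tau$ replaces $(a,b)$ by $(\tau a,b\tau^{-1})$ and leaves $ba$ unchanged, so $K$ is normal in $\Gamma$. Comparing with \eqref{eq:swap}, we also get
\[
H\cap(1+PQ)=K\cap(1+PQ).
\]

\emph{Step 3.} It remains to prove that $\Delta\le K$. Let $r,s\in I$. Taking $a=e_1r$ and $b=se_2^*$, so that $ba=0$, gives $E_{12}(rs)\in K$. Thus $E(R,I^2)\le K$.

Write $h=[E_{12}(r),E_{21}(s)]\in\Gamma(I^2)$ as $1+ab$. Choose $j$ red for $r$, $s$ and the entries of $a,b$. Then choose another such index $k$ for which $E_{jk}(r)=x_k(e_jr)$ and $E_{kj}(s)=y_k(se_j^*)$ lie in $H$. We get $h_{(j,k)}\in H$, so $h\in K$. Consequently all elementary matrices with entries in $I$ commute modulo $K$.

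Now let $g\in\Gamma_n\cap\Gamma(I)$, let $i,j\le n$ be distinct and let $k>n$. By \eqref{eq:conj},
\[
gE_{ij}(r)g^{-1}=g[E_{ik}(r),E_{kj}(1)]g^{-1}=[x_k(ge_ir),\,E_{kj}(1)y_k(w)],\qquad w=e_j^*(g^{-1}-1).
\]
Modulo $K$ the element $x_k(ge_ir)$ equals $E_{ik}(r)$, and it commutes with $y_k(w)$ because $w$ has entries in $I$. So $gE_{ij}(r)g^{-1}\equiv E_{ij}(r)$ modulo $K$. Since $K$ is normal, the image of $E(R,I)$ in $\Gamma(I)/K$ is central. For $g,g'\in\Gamma_n\cap\Gamma(I)$, Whitehead's lemma now gives $[g,g']=[g,\diag(g',g'^{-1})]\in K$.
\end{proof}

\section{Invariant random homomorphisms}\label{sec:hom}

We encode $H$ by a random homomorphism on a fixed abelian group and determine the law of this homomorphism.

\subsection{Passing to an abelian group}
By \eqref{eq:delta} we may form the abelian group
\[
\cA=\{(g\Delta,X)\in\Gamma(I)/\Delta\times\M_\infty(I):\ g-1\equiv X\bmod I^2\}.
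\]
We write it additively, and let $\Gamma$ act by conjugation. Put $\pi(g\Delta,X)=X$ and $\iota(g)=(g\Delta,g-1)$. Then
\begin{equation}\label{eq:iota}
\iota(gh)=\iota(g)+\iota(h)+(0,(g-1)(h-1)).
\end{equation}
So $\iota$ induces a homomorphism $S\to\cA/(0,PQ)$. Its kernel lies in $H$ by Proposition~\ref{prop:lower}. Hence $\cL=\iota(H)+(0,PQ)$ is a subgroup of $\cA$, and $H=S\cap\iota^{-1}(\cL)$. By Lemma~\ref{lem:kernel} there is, on an ergodic extension, an equivariant $\chi:\cA\to\bT$ with kernel $\cL$. Almost surely
\begin{equation}\label{eq:chi}
H=\{g\in S:\chi(\iota(g))=0\},\qquad\chi(0,PQ)=0.
\end{equation}

To use duality, put $\cM=\bigoplus_\NN\cA$ and $L=\bigoplus_\NN I$. Then $\cM^\vee=\Hom(\cA,\bT)$ and $L^\vee=\Hom(I,\bT)$. We regard $\chi$ as a character of $\cM$, and extend $\pi$ componentwise to a map $\cM\to\M_\infty(L)$.

Call a matrix \emph{off-diagonal} if it is supported on a block $Z\times Z'$ with $Z\cap Z'=\varnothing$. For an off-diagonal $X$ over $I$ put $[X]=\iota(1+X)$. For an off-diagonal $X$ over $L$ define $[X]\in\cM$ componentwise. This is additive on each block. Suppose that $u$, $w$ and representatives of all the components of $z\in\cM$ are supported in $[n]$, and let $k>n$. Then \eqref{eq:conj} and the inclusion $E(R,I^2)\le\Delta$ give
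\begin{equation}\label{eq:action}
y_k(w)\cdot z=z+[e_kw\pi(z)],\qquad x_k(u)\cdot z=z-[\pi(z)ue_k^*].
\end{equation}

\subsection{The bilinear part}

\begin{lemma}\label{lem:dichotomy}
Let $w\in\M_{1,\infty}(L)$ have support $Z$. Let $\p\in B^\NN$ be an equivariant random row over a compact right module, and let $\psi\in B^\vee$. For $k\notin Z$ define $f_k\in R^\vee$ by
\[
f_k(r)=\chi[e_krw]+\psi(\p_kr).
\]
Almost surely, either all the $f_k$ vanish or the Ces\`aro averages of $\ex(f_k(1))$ tend to $0$.
\end{lemma}

\begin{proof}
Make $R^\vee$ a right module by $(fr)(s)=f(rs)$. The row $(f_k)$ is equivariant for the copy of $\Gamma$ supported outside $Z$. By Proposition~\ref{prop:finetti}, its entries are conditionally independent and Haar distributed in a closed submodule. If this submodule is non-zero, then evaluation at $1$ is a non-trivial character of it, and the law of large numbers applies.
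\end{proof}

Consider the equivariant random subgroup
\[
Q'=\{w\in\M_{1,\infty}(L):\chi[e_kw]=0\text{ for all large }k\}.
\]
Lemma~\ref{lem:dichotomy} with $\psi=0$ shows that $Q'$ is a left submodule. It also shows that $\chi[uw]=0$ whenever $w\in Q'$ and $u$ is a column over $R$ whose support is disjoint from that of $w$. Apply Proposition~\ref{prop:submodule} to $Q'$. On an ergodic extension we obtain a sub-bimodule $L_0\le L$, a pairing $L_0\times A_2\to N_2$ and a column $v^2\in A_2^\NN$ with
\[
Q'=\{w\in\M_{1,\infty}(L_0):w*v^2=0\}.
\]

The group $N_2$ is generated by finite subgroups, so $B_2=N_2^\vee$ is a profinite right module. Almost surely every element of $N_2$ equals $w*v^2$ for rows $w$ over $L_0$ supported arbitrarily far out. We may therefore define $\p^2\in B_2^\NN$ by
\[
\p^2_i(w*v^2)=\chi[e_iw]\qquad(w\in\M_{1,\infty}(L_0),\ w_i=0).
\]
This is well defined by the preceding paragraph. By additivity $(\p^2u)(w*v^2)=\chi[uw]$ whenever $u$ and $w$ have disjoint supports. Taking $w$ supported far out shows that $\p^2$ is equivariant.

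Let $\p=(\p^1,\p^2)$ and $v=(v^1,v^2)$, with $\p^1,v^1$ as in \eqref{eq:first}. By Proposition~\ref{prop:finetti}, the pair $(\p,v)$ is Haar distributed in $B^\NN\times A^\NN$ for some closed submodules $B\le B_1\times B_2$ and $A\le A_1\times A_2$. The first projections are onto, and they give $A$ and $B$ the structure of $I$-pairings with $P=P(\p)$ and $Q=Q(v)$. The second projections give a map
\[
\{b,l,a\}=b^2(l*a^2)\in\TT\qquad(b\in B,\ l\in L_0,\ a\in A)
\]
which is additive in each variable and continuous in $(b,a)$. Extend it to matrices by $\{\p,X,v\}=\sum\{\p_i,X_{ij},v_j\}$. Then
\begin{equation}\label{eq:balanced}
\{\p,sXt,v\}=\{\p s,X,tv\}
\end{equation}
for matrices $s,t$ over $R$. By construction, almost surely $\chi[X]=\{\p,X,v\}$ for all off-diagonal $X$ over $L_0$.

\subsection{The law of $\chi$}
Put $\cM_0=\pi^{-1}(\M_\infty(L_0))$.

\begin{proposition}\label{prop:law}
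There is a $\Gamma$-invariant character $\chi_0$ of $\cM_0$ such that, given $(\p,v)$, the character $\chi$ is uniform among the extensions to $\cM$ of
\[
z\mapsto\chi_0(z)+\{\p,\pi(z),v\}\qquad(z\in\cM_0).
\]
\end{proposition}

\begin{proof}
Define $\chi_0(z)=\chi(z)-\{\p,\pi(z),v\}$ on $\cM_0$. This random character is equivariant, and it almost surely kills $[X]$ for all off-diagonal $X$ over $L_0$. Its law is invariant, so it almost surely kills the $\Gamma$-submodule $\cM_1$ generated by these elements. By \eqref{eq:action}, the class in $\cM_0/\cM_1$ of a given $z$ is fixed, for all large $n$, by all $x_{n+1}(u)$ and $y_{n+1}(w)$ with $u,w$ supported in $[n]$. So it is fixed by $E(R)$. It is also fixed by some $\Gamma_{>n}$, and hence by $\Gamma$. Thus $\chi_0$ is almost surely $\Gamma$-invariant, and it is constant by ergodicity.

It remains to show that the conditional Fourier coefficients of $\chi$ vanish outside $\cM_0$. Let $z\notin\cM_0$ be supported in $[n]$, let $\psi_i\in B^\vee$ and $\alpha_i\in A^\vee$, and put
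\[
Y=\ex\Bigl(\chi(z)+\sum_{i\le n}\psi_i(\p_i)+\sum_{i\le n}\alpha_i(v_i)\Bigr).
\]
We must prove that $\EE Y=0$. Choose $i$ such that the row $w=e_i^*\pi(z)$ has an entry outside $L_0$. For $k>n$, composition with $y_k(e_i^*)^{-1}$ multiplies $Y$ by $\ex(\chi[e_kw]+\psi_i(\p_k))$, by \eqref{eq:action}. Averaging over $k$ and using Lemma~\ref{lem:dichotomy}, we get $\EE Y=\EE[Y1_{F_w}]$, where
\[
F_w=\{\chi[e_kw]=-\psi_i(\p_k)\text{ for all large }k\}.
\]
Let $w_1,w_2,\dots$ be images of $w$ under finitary permutations, with pairwise disjoint supports. The events $F_{w_j}$ have the same probability as $F_w$. On $F_{w_j}\cap F_{w_{j'}}$ we have $w_j-w_{j'}\in Q'$. For $j\ne j'$ this row has an entry outside $L_0$, so the intersection is null. Hence $F_w$ is null and $\EE Y=0$.
\end{proof}

\section{Invariant random subgroups of $\GL(R)$ and $E(R)$}\label{sec:end}

We assemble a datum from the objects of Section~\ref{sec:hom}, and then specialize the classification.

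\subsection{The classification}
Let $C=L_0^\perp\le\Hom(I,\bT)$. It is compact and closed under $c\mapsto c(s\,\cdot\,t)$. For $m,n\le\infty$ and $(\p,v)\in B^m\times A^n$ let
\[
\gamma(\p,v)\subseteq\M_{m,n}(L)^\vee=\Hom(\M_{m,n}(I),\bT)
\]
be the set of extensions of $\{\p,\cdot,v\}$. It is a coset of $C_{m,n}$, and it is additive in each of $\p$ and $v$. The triples $(\p,v,\xi)$ with $\xi\in\gamma(\p,v)$ form a compact space $\cX_{m,n}$. The projection of $\cX_{m,n}$ to $B^m\times A^n$ is open, being a pullback of the open map $\M_{m,n}(L)^\vee\to\M_{m,n}(L_0)^\vee$. Hence the measure on $\cX_{m,n}$ which is Haar on the base and uniform on the fibers has full support.

Fix an extension $\chi_1\in\cM^\vee$ of $\chi_0$. Since $\pi$ embeds $\cM/\cM_0$ in $\M_\infty(L/L_0)$, we have $\cM_0^\perp=C_\infty\circ\pi$. By Proposition~\ref{prop:law} we may therefore assume, without changing the law of $(\p,v,\chi)$, that
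\[
\chi=\chi_1+\xi\circ\pi,
\]
where $(\p,v,\xi)$ is a random point of $\cX_{\infty,\infty}$.

\begin{lemma}\label{lem:finite}
Let $m,n<\infty$ and $X\in\M_{m,n}(I)$. Then $\xi(X)$ takes finitely many values on the set of $(\p,v,\xi)\in\cX_{m,n}$ with $X\in J(\p,v)$.
\end{lemma}

\begin{proof}
Consider the open subgroups $A_X=\{v\in A^n:X*v=0\}$ and $B_X=\{\p\in B^m:\p*X=0\}$. For a row $w$ of $X$ and $v\in A^n$, the set
\[
G(w,v)=\{\xi(w):b\in B,\ \xi\in\gamma(b,v)\}
\]
is a compact subgroup of $\bT$. Given the first $n$ coordinates $v$ of the random column, each $\chi[e_jw]$ with $j>n$ is uniform on a coset of $G(w,v)$. If $v\in A_X$, then $w\in Q(H)$, so by \eqref{eq:chi} one of these variables almost surely vanishes. Hence $G(w,v)$ is finite for almost every $v\in A_X$. In particular the group $C(X)=\{c(X):c\in C_{m,n}\}$ is finite.

Define $f:B_X\times A_X\to\bT/C(X)$ by $f(\p,v)=\xi(X)$ for $\xi\in\gamma(\p,v)$. This map is biadditive, and it is continuous because its graph is compact. We have seen that $f(\cdot,v)$ has finite image for almost every $v$. Such $v$ form a subgroup, so this holds for every $v$. By symmetry, every $f(\p,\cdot)$ has finite image.

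Thus $A_X$ is covered by the annihilators of the countably many open subgroups of $B_X$. These annihilators are closed subgroups. By Baire's theorem there are open subgroups $B'\le B_X$ and $A'\le A_X$ with $f(B',A')=0$. For $\p'\in B'$ and $v'\in A'$ we have
\[
f(\p+\p',v+v')=f(\p,v+v')+f(\p',v).
\]
Letting $\p$ and $v$ run over finite sets of coset representatives shows that $f$ has finite image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:model} and~\ref{prop:unique}, the map $\fd\mapsto\mu_\fd$ is well defined and injective on isomorphism classes of reduced data. Let $\mu$ be ergodic, and keep the notation above. Put $\kappa=\chi_1\circ\iota$, and let $\beta(\p,v)$ be the set of restrictions of $\gamma(\p,v)$ to $J(\p,v)$. Let $D\le\bT$ be generated by the values of $\kappa$ and of the members of the $\beta(\p,v)$. By Lemma~\ref{lem:finite}, $D$ is countable, and $C$ remains compact when $D$ is made discrete. We check the axioms.

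Condition (D1) is \eqref{eq:balanced}. For (D2), the map $\xi\mapsto\xi|_F$ is continuous with finite image on the clopen subset of $\cX_{m,n}$ where $F\subseteq J(\p,v)$. Its fibers are therefore clopen, and so are their projections to $B^m\times A^n$.

Fix a column $u$ and a row $w$ over $I$. By \eqref{eq:chi}, the continuous function $\chi_1(0,uw)+\xi(uw)$ vanishes almost everywhere on the clopen subset of $\cX_{\infty,\infty}$ where $\p*u=0$ and $w*v=0$. So it vanishes everywhere on that set. At the point $(0,0,0)$ this says that $\chi_1(0,uw)=0$. Hence (D3) holds. Moreover $\chi_1$ kills $(0,\M_\infty(I^2))$, so $\kappa$ is a homomorphism by \eqref{eq:iota}. Since $\chi_0$ is invariant, $\chi_1\circ\tau-\chi_1$ lies in $\cM_0^\perp=C_\infty\circ\pi$ for every $\tau\in\Gamma$. This gives (D4).

We have obtained a datum $\fd$, and $\chi(\iota(g))=\kappa(g)+\xi(g-1)$. By \eqref{eq:chi}, $\mu=\mu_\fd$. By Lemma~\ref{lem:reduce} we may take $\fd$ reduced. This proves the first statement.

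By Lemma~\ref{lem:intermediate}, it remains to decide when $H\le G$ almost surely. If $\rho$ exists, then $\rho(\theta(g))=gG$ on $S(\p,v)$, so $H\le G$. Conversely, suppose that $H\le G$ almost surely. As $\theta$ is onto, the rule $\rho(\theta(g))=gG$ defines a homomorphism $D\to\Gamma/G$. It is invariant because $\Gamma/G$ is abelian, and hence constant. The last paragraph of the proof of Proposition~\ref{prop:model} shows that with positive probability $\kappa(g)=\theta(g)$. It also shows that each value of a member of $\beta$ equals $\theta(1+X)$ with positive probability for some off-diagonal $X$. Since $1+X\in E(R)$, the map $\rho$ has the required properties.
\end{proof}

\subsection{Invariant random subgroups of level $R$}

\begin{proof}[Proof of Theorem~\ref{thm:full}]
Consider a reduced datum with $I=R$. Condition (D3) at $(\p,v)=(0,0)$ gives $C=0$, so each $\beta(\p,v)$ is a single homomorphism. The map $a\mapsto1*a$ is a locally constant module homomorphism from $A$ onto $N$. If $1*a=0$, then (D3) with $w=1$ shows that $a$ is null. Hence $A\cong N$ is finite and $*$ is the module action. The same holds for $B$.

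Choose a column $\ba\in A^k$ and a row $\bb\in B^\ell$ whose entries generate the modules, and put $Q_0=Q(\ba)$. Tensor the exact sequence $P(\bb)\to R^\ell\to B\to0$ with $Q_0$. This identifies $B\otimes_RQ_0$ with the group of $\ell\times k$ matrices whose rows lie in $Q_0$, modulo $P(\bb)Q_0$. Its map to $B^k$ is $Y\mapsto\bb Y$. So $Y\mapsto\langle\bb,Y,\ba\rangle$ induces an isomorphism
\[
J(\bb,\ba)/P(\bb)Q(\ba)\cong\Tor_1^R(B,A).
\]
Every $(\p,v)$ has the form $(\bb s,t\ba)$, and the symbol \eqref{eq:tor} satisfies (D1)--(D3). It follows that the possible $\beta$ are exactly the composites of this symbol with homomorphisms $\Tor_1^R(B,A)\to D$. The possible $\kappa$ are the homomorphisms $K_1(R)\to D$.

A reduced datum of level $R$ thus amounts to $A$, $B$ and a surjection $K_1(R)\oplus\Tor_1^R(B,A)\to D$. If $T$ is the kernel of this surjection, then $\mu_\fd=\mu_{A,B}^T$. For $G=E(R)$, the map $\rho$ exists if and only if the projection to $K_1(R)$ kills $T$. The result now follows from Theorem~\ref{thm:main}.
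\end{proof}

\subsection{Noetherian rings and the integers}

\begin{proposition}\label{prop:noeth}
If $R$ is left and right Noetherian, then the modules $A$, $B$, $N$ and $N'$ of a reduced datum are finite.
\end{proposition}

\begin{proof}
Let $\mathbf r$ be a finite column whose entries generate $I$ as a left ideal. Then $A^0=\{a:I*a=0\}=\{a:\mathbf r*a=0\}$ is open. Let $a\in A^0$, $\p\in B^m$ and $\lambda\in\beta(\p,a)$. Each $u\in J(\p,a)=P(\p)$ has the form $s\mathbf r$, and then $\lambda(u)\in\beta(\p s,a)(\mathbf r)$ by (D1). By (D2) and compactness, the union of all the sets $\beta(\p',a)(\mathbf r)$ is finite. So the images of all such $\lambda$, including the members of $C$, lie in one finite subgroup of $D$. Embed this subgroup in a torus $\TT^h$.

We may now regard $C$ as a group of characters of the bimodule $I^{\oplus h}$. Let $\Lambda\le I^{\oplus h}$ be its annihilator, and let $\mathbf l$ be a finite column whose entries generate $\Lambda$ as a left module. Regard $\lambda$ as a character of $P(\p)^{\oplus h}$. By duality, it is the restriction of an element of $C_{m,1}$ if and only if it kills every element of $P(\p)^{\oplus h}$ of the form $s\mathbf l$.

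For such an element, the set $F$ of the $h$ components of $\mathbf l$ lies in $J(\p s,a)$, and $\lambda(s\mathbf l)=\lambda'(\mathbf l)$ for some $\lambda'\in\beta(\p s,a)$. By (D2) and compactness there is a neighborhood of $0$ in $A^0$, independent of $\p s$, on which $\beta(\p s,a)|_F=\beta(\p s,0)|_F$. For $a$ in this neighborhood, $\lambda'$ agrees on $F$ with a map whose coefficients lie in $C$, by \eqref{eq:zero}. So $\lambda'(\mathbf l)=0$, and $a$ is null.

Thus $A$ is discrete, hence finite. Since $I$ is finitely generated as a right ideal, $I\otimes_RA$ and its quotient $N$ are finite. The argument for $B$ and $N'$ is the mirror image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
Given the parameters of \eqref{eq:Z}, take $I=d\ZZ$, $A=\widehat\ZZ^k$, $B=\widehat\ZZ^\ell$ and $\kappa=0$. Let $a\mapsto d*a$ and $b\mapsto b*d$ be the reductions onto $\bigoplus\ZZ/n_j$ and $\bigoplus\ZZ/m_i$. The last line of \eqref{eq:Z} defines cosets satisfying (D1) and (D2). If $dX=uw$ with $u\in P(\p)$ and $w\in Q(v)$, then $\p^iXv^j$ is divisible by $dm_in_j$ and $X$ is divisible by $d$. This gives (D3). So \eqref{eq:Z} is the intersection of a $\mu_\fd$-random subgroup with $\SL_\infty(\ZZ)$. Its law is ergodic by Proposition~\ref{prop:model} and Lemma~\ref{lem:intermediate}.

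Conversely, let $\mu_\fd\ne\delta_{\{1\}}$ be carried by $\Sub(\SL_\infty(\ZZ))$, with $\fd$ reduced. Then $I=d\ZZ$ with $d\ge1$. Evaluation at $d$ identifies $C$ with a finite subgroup of $D$, and $dC=0$ by (D3).

We first remove $\kappa$. We use the theorem of Bass--Lazard--Serre and Mennicke that $\SL_\infty(\ZZ)\cap\Gamma(J)=E(\ZZ,J)$ for every ideal $J$ \cite{BLS,Men}. Modulo $C$, the map $\kappa$ is conjugation-invariant and kills elementary matrices. So $\kappa(E(\ZZ,I))\le C$. Also $\kappa$ kills $E(\ZZ,I^2)$, by \eqref{eq:delta}. The map $1+dX\mapsto X$ identifies $E(\ZZ,I)/E(\ZZ,I^2)$ with the matrices of trace zero in $\M_\infty(\ZZ/d)$, which form a direct summand. Hence on $\SL_\infty(\ZZ)\cap\Gamma(I)$ we have $\kappa(g)=c(g-1)$ for some $c\in C_\infty$. This term is absorbed by the uniform choice of $\lambda$.

The modules are finite by Proposition~\ref{prop:noeth}. Choose generating tuples $\ba\in A^k$ and $\bb\in B^\ell$. By the Smith normal form we may arrange that
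\[
Q(\ba)=\bigoplus_j dn_j\ZZ\,e_j^*,\qquad P(\bb)=\bigoplus_i dm_i\ZZ\,e_i
\]
with positive integers $m_i,n_j$. Then $J(\bb,\ba)$ is free on the matrices $d\lcm(m_i,n_j)e_ie_j^*$. Choose $\lambda_0\in\beta(\bb,\ba)$ and let $\epsilon_{ij}$ be its values on this basis. By (D3), $d\gcd(m_i,n_j)\epsilon_{ij}=0$.

A Haar random pair $(\p,v)$ can be realized as $(\bb s,t\ba)$, where $s$ and $t$ are independent Haar random matrices over $\widehat\ZZ$ of sizes $\ell\times\NN$ and $\NN\times k$. All the expressions involved depend only on $s$ and $t$ modulo a fixed integer, so we may replace them by integral matrices. By (D1), the map $dX\mapsto\lambda_0(d\,sXt)$ belongs to $\beta(\p,v)$. Adding a Haar random element of $C_\infty$ gives a uniform element of $\beta(\p,v)$. Let $\p^i$ be the rows of $s$ and $v^j$ the columns of $t$, and replace $D$ by the finite group generated by $C$ and the $\epsilon_{ij}$. Then \eqref{eq:H} becomes \eqref{eq:Z}.
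\end{proof}

\end{document}
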